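\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\W}{\mathbb W}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathcal G}
\newcommand{\F}{\mathcal F}

\title[Finite-size corrections for the 2D Gaussian free field]{Finite-size corrections to the Poisson-Dirichlet statistics of the two-dimensional discrete Gaussian free field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\footnotesize\noindent{\slshape\bfseries Abstract.}
Arguin and Zindy proved that the overlaps of the two-dimensional discrete Gaussian free field at low temperature converge to $0$ or $1$, with Poisson-Dirichlet statistics. We compute the first correction to this limit. It has order $(\log N)^{-1/2}$ and agrees with the formula conjectured by Derrida and Mottishaw for branching models. The result covers the low-temperature phase, the critical temperature and the crossover between them. It also holds locally, on any window of overlaps much longer than $(\log\log N)^2/\log N$ and as far from $0$ and $1$. Poisson-Dirichlet statistics persist at this order, with a parameter that depends on the scale. The same proof establishes the Derrida--Mottishaw conjecture for branching Brownian motion.\par}

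\bigskip

\section{Introduction}

\subsection{The model}
Let $V_N=\{1,\dots,N\}^2$, and let $G_N(v,w)$ be the expected number of visits to $w$ by a simple random walk started at $v$ and killed when it leaves $V_N$. The Gaussian free field (GFF) is the centered Gaussian vector $(\phi_v,v\in V_N)$ with covariance $G_N$. Its law is denoted by $\p$. The {\it Gibbs measure} at inverse temperature $\beta$ and the {\it overlap} are
$$
\G_{\beta,N}(v):=\frac{e^{\beta\phi_v}}{Z},\quad Z:=\sum_{w\in V_N}e^{\beta\phi_w},
\qquad q(v,w):=\frac{G_N(v,w)}{\frac1\pi\log N^2}.
$$
We study the {\it two-overlap distribution function}
$$
x_{\beta,N}(r):=\E\,\G_{\beta,N}^{\times2}\{q(v,w)\le r\}.
$$
The critical inverse temperature is $\beta_c=\sqrt{2\pi}$. We use the parameters
$$
n:=4\log N,\qquad b:=\beta/\beta_c,\qquad a:=b-1 .
$$
Throughout, $N$ is large and $\beta$ may depend on $N$, subject only to $1\le b\le n$. The constants $c$, $C$ and those implied by $O(\cdot)$ are absolute, except that they may depend on the number $s$ of replicas when there is one.

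\subsection{Main results}
Arguin \& Zindy \cite{AZ} proved that, for fixed $\beta>\beta_c$ and $0<r<1$,
\begin{equation}\label{eq:AZ}
\lim_{N\to\infty}x_{\beta,N}(r)=\beta_c/\beta .
\end{equation}
They deduced Poisson-Dirichlet statistics for the overlaps of several replicas. Biskup \& Louidor \cite{BL} then obtained the limit of the Gibbs measure itself. Pain \& Zindy \cite{PZ} treated two temperatures, and Ganguly \& Nam \cite{GN} treated a large class of log-correlated fields. These are limit theorems, in which the overlaps strictly between $0$ and $1$ disappear.

Derrida \& Mottishaw \cite{DM,DM2} predicted how they disappear for directed polymers on trees and for branching Brownian motion (BBM). In the present normalization, their conjecture is that the mean overlap distribution has on $(0,1)$ the asymptotic density
\begin{equation}\label{eq:DM}
\frac{1}{b\sqrt{2\pi n}}\times
\begin{cases}
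r^{-3/2}(1-r)^{-3/2},&\beta>\beta_c,\\
r^{-3/2}(1-r)^{-1/2},&\beta=\beta_c.
\end{cases}
\end{equation}
Chataignier \& Pain \cite{CP} record this conjecture for BBM and study the corresponding question for $\beta<\beta_c$, where the decay is exponential. To our knowledge, \eqref{eq:DM} has not been proved for BBM or for the GFF. We prove it for both, in a stronger form.

The two cases of \eqref{eq:DM} are the extremes of a single formula. Set
\begin{equation}\label{eq:p}
\Lambda(\theta):=\int_0^\infty ze^{-z^2/2-\theta z}\,dz,\qquad
p(r):=\frac{r^{-3/2}(1-r)^{-1/2}}{b\sqrt{2\pi n}}\,
\frac{\Lambda\big(a\sqrt{n(1-r)}\big)}{\Lambda(a\sqrt n)} .
\end{equation}
Since $\Lambda(0)=1$ and $\Lambda(\theta)\sim\theta^{-2}$ as $\theta\to\infty$, $p(r)$ is asymptotic to \eqref{eq:DM} when $\beta$ is fixed.

\begin{theorem}\label{thm:overlap}
There is a constant $C_0$ with the following property. Let $r\in(0,1)$ satisfy $\tau:=n\min(r,1-r)\ge C_0(\log n)^2$, and put $\eta:=(\log n)^{1/2}\tau^{-3/4}$. Then
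\begin{equation}\label{eq:main}
x_{\beta,N}(r)=1-\int_r^1p(u)\,du+O(\eta).
\end{equation}
For fixed $\beta>\beta_c$, and more generally whenever $b\ge1+1/\log n$,
\begin{equation}\label{eq:low}
x_{\beta,N}(r)=\frac{\beta_c}{\beta}\left(1+\frac{2r-1}{\sqrt{2\pi r(1-r)\log N}}\right)+O(\eta).
\end{equation}
At the critical temperature,
\begin{equation}\label{eq:crit}
x_{\beta_c,N}(r)=1-\sqrt{\frac{1-r}{2\pi r\log N}}+O(\eta).
\end{equation}
\end{theorem}

For fixed $r$, the error has order $(\log\log N)^{1/2}(\log N)^{-3/4}$. Integrating \eqref{eq:low} gives the exact rate of convergence in \eqref{eq:AZ}:
$$
\int_0^1\Big|x_{\beta,N}(r)-\frac{\beta_c}\beta\Big|\,dr\sim\frac{\beta_c}{\beta}\sqrt{\frac{2}{\pi\log N}},\qquad\beta>\beta_c .
$$
The next theorem shows that $p$ describes the overlap on much shorter intervals than Theorem \ref{thm:overlap} can resolve.

\begin{theorem}\label{thm:local}
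There is a constant $C_0$ such that, for every interval $J$ with endpoints $r_1<r_2$ and $L:=n\min(r_1,r_2-r_1,1-r_2)\ge C_0(\log n)^2$,
$$
\E\,\G_{\beta,N}^{\times2}\{q(v,w)\in J\}
=\Big(1+O\big((\log n)^{1/2}L^{-1/4}\big)\Big)\int_Jp(r)\,dr .
$$
\end{theorem}

Now take $s$ replicas $v_1,\dots,v_s$ and write $q_{ll'}=q(v_l,v_{l'})$. A Poisson-Dirichlet variable of parameter $\alpha\in(0,1)$ is obtained by ranking the atoms of a Poisson process of intensity $z^{-1-\alpha}dz$ on $(0,\infty)$ and dividing them by their sum. At a given level $r$, the whole correction of order $(\log N)^{-1/2}$ is absorbed by a change of $\alpha$.

\begin{theorem}\label{thm:PD}
Let $r$ and $\eta$ be as in Theorem \ref{thm:overlap}, with $C_0$ large enough. Let $\xi$ be a Poisson-Dirichlet variable of parameter $x_{\beta,N}(r)$. For every $s\ge2$ and $F:\{0,1\}^{s(s-1)/2}\to[-1,1]$,
$$
\E\,\G_{\beta,N}^{\times s}\big[F(1_{\{q_{ll'}>r\}})\big]
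=E\Big[\sum_{k_1,\dots,k_s}\xi_{k_1}\cdots\xi_{k_s}F(\delta_{k_lk_{l'}})\Big]+O(\eta).
$$
\end{theorem}

Finally, consider standard binary BBM with branching rate $1$ at time $\mathsf t$. The Gibbs weight of a particle at position $X$ is proportional to $e^{\beta X}$. The overlap of two particles is the fraction of $[0,\mathsf t]$ during which their lineages coincide.

\begin{theorem}\label{thm:BBM}
Theorems \ref{thm:overlap}, \ref{thm:local} and \ref{thm:PD} hold for BBM, with $\beta_c=\sqrt2$, $n=2\mathsf t$, and $\log N$ replaced by $\mathsf t/2$.
\end{theorem}

We do not treat windows of overlaps as short as $1/\log N$, nor the branching random walks with non-Gaussian steps that are also considered in \cite{DM}. The error terms are not claimed to be optimal.

As in Bovier \& Kurkova \cite{BK} and in \cite{AZ}, we use Gaussian integration by parts. It relates $x_{\beta,N}$ to the mean slope, across scales, of the field around a sampled point. For branching random walks, the corresponding trajectory is known to fluctuate like a Brownian meander at $\beta_c$ (Madaule \cite{Ma}), an excursion above $\beta_c$ (Chen, Madaule \& Mallein \cite{CMM}), and a tilted meander in between (Pain \cite{Pa}). These results explain the form of \eqref{eq:p}, but we do not use them. We show instead that the trajectory is conditionally a Brownian motion repelled by an exponential potential, which we call a soft wall. By monotonicity, it is enough to locate this wall up to $O(\log n)$.

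Section \ref{sec:dec} constructs the soft wall and states the estimate we need on it, Theorem \ref{thm:wall}. Section \ref{sec:proofs} deduces the four theorems above. Theorem \ref{thm:wall} is proved in Section \ref{sec:wall}. The standard results used along the way are stated in the Appendix.

\section{The decomposition around a vertex and a soft wall}\label{sec:dec}

We work with $H:=\beta_c\phi$. Its covariance is $R:=2\pi G_N=nq$, and $Z=\sum_we^{bH_w}$. Note that $0\le R(v,w)\le R(v,v)$.

The first lemma is a lattice form of the splitting of the continuum GFF into circle averages and a remainder. It is related to the concentric decomposition of \cite{BL}. One can think of $B_t$ as the average of the metric graph GFF \cite{Lu} on a level set of the Green function, but we give a direct proof.

\begin{lemma}\label{lem:dec}
Fix $v\in V_N$ and let $T=R(v,v)$. The field $H$ can be realized as
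$$
H_w=B_{R(v,w)}+H^\perp_w,\qquad w\in V_N,
$$
where $(B_t,t\le T)$ is a standard Brownian motion and $H^\perp$ is an independent centered Gaussian field.
\end{lemma}

\begin{proof}
Put $f=R(v,\cdot)$. We must show that $R(w,w')-f(w)\wedge f(w')$ is positive semidefinite. For functions that vanish outside $V_N$, let $\mathcal E(\psi,\psi')=\frac1{8\pi}\sum_e\nabla_e\psi\,\nabla_e\psi'$, where the sum is over the edges of $\Z^2$. Then $\mathcal E(R(w,\cdot),\psi)=\psi(w)$.

For $0\le t<T$, let $E_t$ be the set of edges with exactly one endpoint in $\{f>t\}$. Since $f(v)>t$,
$$
\frac1{8\pi}\sum_{e\in E_t}|\nabla_ef|=\mathcal E(f,1_{\{f>t\}})=1 .
$$
Given real numbers $c_w$, put $\psi=\sum_wc_wR(w,\cdot)$. By the Cauchy-Schwarz inequality,
$$
\Big(\sum_wc_w1_{\{f(w)>t\}}\Big)^2=\mathcal E(\psi,1_{\{f>t\}})^2\le\frac1{8\pi}\sum_{e\in E_t}\frac{(\nabla_e\psi)^2}{|\nabla_ef|}.
$$
An edge $e$ belongs to $E_t$ for a set of $t$ of length $|\nabla_ef|$. Integration over $t$ therefore gives
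$$
\sum_{w,w'}c_wc_{w'}\big(f(w)\wedge f(w')\big)\le\mathcal E(\psi,\psi)=\sum_{w,w'}c_wc_{w'}R(w,w').
$$
\end{proof}

Write $\p^v$ for the joint law of $(H,B)$ in Lemma \ref{lem:dec}. We define a probability $\Q$ in three steps. First sample $H$. Then sample $v_1,v_2,\dots$ independently from $\G_{\beta,N}$. Finally sample $B$ from its conditional law given $H$ under $\p^{v_1}$. Expectations are written $\Q[\,\cdot\,]$. Put
$$
R_{ll'}:=R(v_l,v_{l'}),\qquad T:=R_{11},\qquad Y_t:=t-B_t,\qquad U_w:=R(v_1,w)+H_w^\perp .
$$
The processes $B$ and $Y$ are kept constant after time $T$. Note that $H_w=U_w-Y_{R(v_1,w)}$.

Let $\W_x$ be the law of Brownian motion started at $x$. For a finitely supported positive measure $\nu$ on $[0,T]$, the {\it soft wall law} $\pi_\nu$ and its {\it mean potential} $M_\nu$ are
$$
\pi_\nu(dY)\propto\exp\Big(-aY_T-\int e^{-bY_t}\nu(dt)\Big)\W_0(dY),\qquad
M_\nu(I):=\pi_\nu\Big[\int_Ie^{-bY_t}\nu(dt)\Big].
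$$

\begin{lemma}\label{lem:cond}
Fix $s\ge1$, and let $\Gamma$ be an independent Gamma variable of shape $s$ and scale $1$. Define
$$
\lambda:=\Gamma/Z,\qquad\nu:=\lambda\sum_we^{bU_w}\delta_{R(v_1,w)},\qquad\F_s:=\sigma(v_1,\dots,v_s,H^\perp,\lambda).
$$
Under $\Q$, the law of $Y$ given $\F_s$ is proportional to $\prod_{l=2}^se^{-bY_{R_{1l}}}\,\pi_\nu(dY)$. Moreover, when $s=1$, every interval $I$ satisfies
\begin{equation}\label{eq:potential}
\Q(R_{12}\in I)=\Q[M_\nu(I)],\qquad M_\nu(I)\le\Q[\Gamma\mid\F_1].
\end{equation}
\end{lemma}

\begin{proof}
Given the other variables, $\lambda$ has density $Z^s\lambda^{s-1}e^{-\lambda Z}/(s-1)!$. The factor $Z^s$ cancels the denominators of the $s$ Gibbs weights. For given $v_1,\dots,v_s$, the joint law is thus
$$
\frac{\lambda^{s-1}}{(s-1)!}\,e^{-\lambda Z}\,e^{bB_T}\prod_{l=2}^se^{bH_{v_l}}\ d\lambda\,d\p^{v_1}.
$$
By the Cameron-Martin formula, the law of $Y$ under $\p^{v_1}$ is $e^{Y_T-T/2}\,\W_0(dY)$, and $Y$ is independent of $H^\perp$. Also $\lambda Z=\int e^{-bY}d\nu$. Collecting the factors that depend on $Y$ proves the first claim. The second follows by taking conditional expectations in
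$$
\int_Ie^{-bY}d\nu=\Gamma\,\G_{\beta,N}\{w:R(v_1,w)\in I\}.
$$
\end{proof}

To state the estimate on soft walls, define
\begin{equation}\label{eq:rho}
\gamma(u):=\sqrt{\frac2{\pi u}}\,\Lambda(a\sqrt u),\quad
\rho_T(t):=\frac{\gamma(T-t)}{\sqrt{2\pi t^3}\,\gamma(T)},\quad
m(t):=\int_0^n(t\wedge u)\rho_n(u)\,du-at .
\end{equation}
Then $p(r)=n\rho_n(rn)/b$. The function $\Lambda$ decreases, while $\theta^2\Lambda(\theta)=\int_0^\infty ze^{-z-z^2/2\theta^2}dz$ increases. Hence
\begin{equation}\label{eq:reg}
u^{1/2}\gamma(u)\text{ is nonincreasing},\qquad u^{3/2}\gamma(u)\text{ is nondecreasing}.
\end{equation}
In particular,
\begin{equation}\label{eq:rhobound}
cT^{-3/2}\le\rho_T(t)\le C\min(t,T-t)^{-3/2}.
\end{equation}

\begin{theorem}\label{thm:wall}
Let $10\log n\le K\le\sqrt n$ and $\delta:=n^{-10}$. Suppose that $|T-n|\le K$ and $\nu([0,T])\le e^{bK}$.
\begin{enumerate}
\item[(a)] For $0<t<n$, we have $0\le m(t)\le C\sqrt n$. If $a>0$, then
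$$
|m(t)-m_*(t)|\le\frac2a,\qquad\text{where } m_*(t):=\sqrt{\frac{8t(n-t)}{\pi n}} .
$$
\item[(b)] Let $0<t<n-K$. Then $\pi_\nu[Y_t\mid\min Y\ge-K]\ge m(t)-CK$. For any $s\ge1$ and $t_2,\dots,t_s\in[0,T]$, the mean of $Y_t$ under the law proportional to $\prod_{l=2}^se^{-bY_{t_l}}\pi_\nu(dY)$ is at most $m(t)+CK$.
\item[(c)] Suppose also that $\pi_\nu(\min Y<-K)\le\delta$. Let $I$ be an interval with endpoints $t_-<t_+$ such that $L_*:=\min(t_-,t_+-t_-,n-t_+)\ge C_1K^2$, where $C_1$ is a large absolute constant. Then
$$
bM_\nu(I)=\big(1+O(K^{1/2}L_*^{-1/4})\big)\int_I\rho_n(t)\,dt .
$$
\end{enumerate}
\end{theorem}

The quantities $m$ and $\rho_n$ do not depend on $\nu$. This is why no information on the extremal process is needed.

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{The boundary and the position of the wall}
We first check the hypotheses of Theorem \ref{thm:wall}. Apart from Lemma \ref{lem:dec}, this is the only step that is specific to the GFF.

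\begin{lemma}\label{lem:apriori}
There is an absolute constant $\kappa\ge10$ such that, with $K:=\kappa\log n$, each of the following events has $\Q$-probability at least $1-n^{-20}$:
\begin{enumerate}
\item[(i)] $|T-n|\le K$;
\item[(ii)] $R_{13}\ge (R_{12}\wedge R_{23})-K$;
\item[(iii)] $\sum_we^{bU_w}\le e^{bK}Z/n$;
\item[(iv)] $\min Y\ge-K$.
\end{enumerate}
Moreover, $\Q[Y_t^2]\le Cn^2$ for all $t$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:max}, the event $\{\max H\ge n-3\log n\}$ has probability at least $1-n^{-30}$. Since $b\ge1$, on this event
$$
\G_{\beta,N}(v)\le e^{b(H_v-\max H)}\le e^{H_v-\max H}\le n^3e^{H_v-n}.
$$
Let $d\widetilde\p^v=e^{H_v-R(v,v)/2}d\p^v$. Under this law, $Y$ is a standard Brownian motion and the law of $H^\perp$ is unchanged. We have $R(v,v)\le n+C$ and $e^{n/2}=N^2$. So every event $\mathcal A$ that depends on $(v_1,H,B)$, with section $\mathcal A_v$ at $v_1=v$, satisfies
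\begin{equation}\label{eq:transfer}
\Q(\mathcal A)\le n^{-30}+\frac{Cn^3}{N^2}\sum_{v\in V_N}\widetilde\p^v(\mathcal A_v).
\end{equation}

{\it Proof of (i) and (ii).} Let $A_N$ be the set of vertices at distance at least $Nn^{-30}$ from $V_N^c$. By \eqref{eq:transfer}, $\Q(v_1\notin A_N)\le Cn^{-27}$. Put $R^0(v,w):=n-4\log(1\vee\|v-w\|)$. Lemma \ref{lem:green} gives $R\le R^0+C$ everywhere, and
\begin{equation}\label{eq:bulk}
|R(v,w)-R^0(v,w)|\le C\log n,\qquad v\in A_N,\ w\in V_N .
\end{equation}
This proves (i). Together with the triangle inequality, it also proves (ii).

{\it Proof of (iii).} The variance of $H^\perp_w$ is $R(w,w)-R(v,w)$. Therefore
$$
\widetilde\E^v\sum_we^{U_w}\le C\sum_we^{(n+R(v,w))/2}\le Ce^n\sum_w(1\vee\|v-w\|)^{-2}\le Cne^n .
$$
By Markov's inequality and \eqref{eq:transfer}, $\sum_we^{U_w}\le n^{30}e^n$ outside an event of $\Q$-probability at most $Cn^{-26}$. If also $\max H\ge n-3\log n$, then $\sum_we^{bU_w}\le(n^{30}e^n)^b\le n^{33b}Z$.

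{\it Proof of (iv).} For each integer $k\in[0,n]$, partition $V_N$ into rectangles whose sides have between $\frac12Ne^{-k/4}$ and $2Ne^{-k/4}$ points. There are at most $4e^{k/2}$ of them. Let $X_k(v)$ be the average of $H$ over the rectangle that contains $v$. Averaging $R\le R^0+C$ shows that $\operatorname{Var}X_k(v)\le k+C$. By the exponential Markov inequality,
\begin{equation}\label{eq:barrier}
\p\big(\exists k,v:X_k(v)>k+30\log n\big)\le\sum_{k}4e^{k/2}e^{(k+C)/2}e^{-k}n^{-30}\le Cn^{-29}.
\end{equation}
The same bound holds under $\Q$, since $H$ has the same law.

Let $v\in A_N$ and $k\le T\wedge n$. Under $\widetilde\p^v$, the variable $B_k-X_k(v)$ is Gaussian, with mean and variance
$$
k-\operatorname{avg}_wR(v,w)\qquad\text{and}\qquad k+\operatorname{Var}X_k(v)-2\operatorname{avg}_w\big(k\wedge R(v,w)\big).
$$
The averages are over the rectangle of $v$, where $R(v,w)\ge k-C\log n$ by \eqref{eq:bulk}. Both quantities are thus at most $C\log n$. Hence $\widetilde\p^v(B_k-X_k(v)>C'\log n)\le n^{-30}$ for a suitable $C'$.

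Every $t\le T$ lies within distance $C$ of such an integer $k$. With $\widetilde\p^v$-probability at least $1-n^{-30}$, the Brownian motion $Y$ oscillates by at most $\log n$ on every interval of length $C$. Combining these facts with \eqref{eq:transfer} and \eqref{eq:barrier} proves (iv).

Finally, $T\le2n$, so $\Q[e^{B_t^2/8n}]\le\sum_v\E^v[e^{B_t^2/8n}]\le\sqrt2\,e^{n/2}$. Jensen's inequality gives $\Q[B_t^2]\le Cn^2$, and the bound on $Y_t$ follows.
\end{proof}

For the rest of this section, $K=\kappa\log n$. In the notation of Lemma \ref{lem:cond}, consider the $\F_s$-measurable event
$$
\Omega_s:=\{|T-n|\le K,\ \nu([0,T])\le e^{bK}\}.
$$
It holds whenever (i), (iii) and $\Gamma\le n$ hold. Hence $\Q(\Omega_s^c)\le3n^{-20}$.

\subsection{The two-overlap distribution}

\begin{proposition}\label{prop:ibp}
For $s\ge1$, $F=F(v_1,\dots,v_s)\in[-1,1]$ and $0<t<n-K$,
$$
b\,\Q\Big[F\cdot\Big(s\,(t\wedge R_{1,s+1})-\sum_{l=2}^st\wedge R_{1l}\Big)\Big]=\big(at+m(t)\big)\Q[F]+O(K).
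$$
\end{proposition}

\begin{proof}
Under $\p^v$, the covariance of $B_t$ and $H_w$ is $t\wedge R(v,w)$. Gaussian integration by parts, for each fixed $v_1,\dots,v_s$, gives
$$
\Q[FB_t]=b\,\Q\Big[F\cdot\Big(\sum_{l=1}^st\wedge R_{1l}-s\,(t\wedge R_{1,s+1})\Big)\Big].
$$
Since $Y_t=(t\wedge T)-B_t$, the left side in the statement equals $\Q[F\cdot(a(t\wedge T)+Y_t)]$. By Lemma \ref{lem:apriori}(i), replacing $t\wedge T$ by $t$ changes this by $O(n^{-18})$. It is therefore enough to prove that
\begin{equation}\label{eq:profile}
\Q\Big[\big|\Q[Y_t\mid\F_s]-m(t)\big|\Big]\le CK .
\end{equation}

Since $\Q[Y_t^2]\le Cn^2$, an event of probability $O(n^{-20})$ contributes $O(n^{-9})$ to the expectations below. Apply Lemma \ref{lem:cond} with one replica, and then the lower bound of Theorem \ref{thm:wall}(b). This gives
$$
\Q[Y_t]\ge(m(t)-CK)\,\Q\big(\Omega_1\cap\{\min Y\ge-K\}\big)-Cn^{-9}\ge m(t)-C'K .
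$$
So the variable $\Delta:=m(t)+CK-\Q[Y_t\mid\F_s]$ has mean at most $C''K$. By Lemma \ref{lem:cond} and the upper bound of Theorem \ref{thm:wall}(b), $\Delta\ge0$ on $\Omega_s$. Thus $\Q[|\Delta|]=O(K)$, which is \eqref{eq:profile}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:overlap}]
The function $\Phi(t):=b\,\Q[t\wedge R_{12}]$ is concave, with right derivative $b(1-x_{\beta,N}(t/n))$. Proposition \ref{prop:ibp} with $s=1$ and $F=1$ says that $\Phi=\Phi_0+O(K)$ on $(0,n-K)$, where $\Phi_0(t):=at+m(t)$. By \eqref{eq:rho}, $\Phi_0'(t)=\int_t^n\rho_n$ and $\Phi_0''=-\rho_n$.

Take $t=rn$ and $L=K^{1/2}\tau^{3/4}$. If $C_0$ is large, then $L\le\tau/4$. By \eqref{eq:rhobound}, $|\Phi_0''|\le C\tau^{-3/2}$ on $[t-L,t+L]$. The right derivative of $\Phi$ at $t$ lies between its difference quotients on $[t,t+L]$ and $[t-L,t]$. Therefore
$$
b\big(1-x_{\beta,N}(r)\big)=\Phi_0'(t)+O(K/L+L\tau^{-3/2})=\int_{rn}^n\rho_n+O(\eta).
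$$
This is \eqref{eq:main}. For $b=1$, the identity $\int_r^1u^{-3/2}(1-u)^{-1/2}du=2\sqrt{(1-r)/r}$ gives \eqref{eq:crit}.

If $a\ge1/\log n$, Theorem \ref{thm:wall}(a) allows us to use $\Phi_0(t)=at+m_*(t)$ instead. Its second derivative obeys the same bound, and
$$
m_*'(rn)=\sqrt{\frac2{\pi n}}\,\frac{1-2r}{\sqrt{r(1-r)}} .
$$
We obtain $x_{\beta,N}(r)=(1-m_*'(rn))/b+O(\eta)$, which is \eqref{eq:low}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Take $s=1$ and $I=nJ$. By Lemma \ref{lem:cond}, Lemma \ref{lem:apriori}(iv) and Markov's inequality, $\pi_\nu(\min Y<-K)\le\delta$ outside an event of probability at most $n^{-10}$. Theorem \ref{thm:wall}(c) therefore applies outside an $\F_1$-measurable event of probability at most $2n^{-10}$.

Now use \eqref{eq:potential}. By the Cauchy-Schwarz inequality, the exceptional event contributes at most $Cn^{-5}$ to $\Q[M_\nu(I)]$. This is smaller than the stated error, which is at least $cn^{-5/2}$ by \eqref{eq:rhobound} and $b\le n$.
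\end{proof}

\subsection{Poisson-Dirichlet statistics}
We show that the Ghirlanda-Guerra identities \cite{GG} hold with error $O(\eta)$, and then use the classical recursion on the number of replicas.

\begin{proof}[Proof of Theorem \ref{thm:PD}]
Put $t=rn$, $\alpha=x_{\beta,N}(r)$ and $L=K^{1/2}\tau^{3/4}\ge K$. Applying \eqref{eq:main} at $(t\pm2L)/n$ and using \eqref{eq:rhobound}, we get
\begin{equation}\label{eq:window}
\Q(|R_{12}-t|\le L)=O(\eta).
\end{equation}
For $F=F(v_1,\dots,v_s)\in[-1,1]$, define
$$
\Psi(u):=\Q\Big[F\cdot\Big(s\,(u\wedge R_{1,s+1})-\sum_{l=2}^su\wedge R_{1l}\Big)\Big]-\Q[F]\,\Q[u\wedge R_{12}].
$$
By Proposition \ref{prop:ibp}, $\Psi=O(K)$ on $[t,t+L]$. By \eqref{eq:window}, the right derivative of $\Psi$ oscillates by $O(\eta)$ on this interval. Its value at $t$ is therefore $O(K/L+\eta)=O(\eta)$. In other words,
\begin{equation}\label{eq:GG}
s\,\Q[F;R_{1,s+1}>t]=(1-\alpha)\Q[F]+\sum_{l=2}^s\Q[F;R_{1l}>t]+O(\eta).
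\end{equation}
By symmetry, any of the first $s$ replicas can play the role of $v_1$.

Let $\Pi_s$ be the graph on $\{1,\dots,s\}$ in which $l$ and $l'$ are joined when $R_{ll'}>t$. By Lemma \ref{lem:apriori}(ii), outside an event of probability $O(n^{-20})$, a failure of transitivity forces some $R_{ll'}$ into $(t-K,t]$. By \eqref{eq:window}, $\Pi_{s+1}$ is thus a disjoint union of cliques with probability $1-O(\eta)$. We identify such graphs with partitions.

Fix a partition $\Pi$ of $\{1,\dots,s\}$ and a block $D$ of $\Pi$. Apply \eqref{eq:GG} with $F=1_{\{\Pi_s=\Pi\}}$ and a replica in $D$. This gives
$$
\Q\big(\Pi_{s+1}\text{ is $\Pi$ with $s+1$ added to }D\big)=\frac{|D|-\alpha}{s}\,\Q(\Pi_s=\Pi)+O(\eta).
$$
Up to $O(\eta)$, the rest of the event $\{\Pi_s=\Pi\}$ is the case where $s+1$ forms a new block. These are the transition probabilities of the partition obtained by sampling from a Poisson-Dirichlet variable of parameter $\alpha$, see \cite[Section 3.2]{Pi}. Induction on $s$ concludes the proof.
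\end{proof}

\subsection{Branching Brownian motion}

\begin{proof}[Proof of Theorem \ref{thm:BBM}]
Let $H_v$ be $\sqrt2$ times the position of the particle $v$ at time $\mathsf t=n/2$. Given the genealogical tree, $H$ is a centered Gaussian field with covariance $R=nq$. Lemma \ref{lem:dec} holds with $B_t$ equal to $\sqrt2$ times the position of the ancestor of $v$ at time $t/2$. We add the tree to $\F_s$, allow $F$ to depend on it, and integrate by parts conditionally on it. It only remains to prove Lemma \ref{lem:apriori}.

Items (i) and (ii) always hold. The bound on $\Q[Y_t^2]$ is proved as before, since the mean number of particles is $e^{n/2}$. The sum of $e^{\sqrt2X-2u}$ over the positions $X$ of the particles alive at time $u$ is a martingale of mean one. By Doob's inequality, (iv) fails with probability at most $e^{-K}$.

For (iii), we first bound the maximum from below. The population at time $u=30\log n$ is geometric with mean $n^{30}$. So, with probability $1-O(n^{-29})$, there are at least $n$ particles at that time and all of them lie above $-2u$. By Lemma \ref{lem:max}, each of them independently has, with probability at least $1/2$, a descendant at time $\mathsf t$ that gains at least $\sqrt2(\mathsf t-u)-C\log n$. Hence the event $\mathcal M:=\{\max H\ge n-C_2\log n\}$ has probability $1-O(n^{-29})$ for some $C_2$.

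On $\mathcal M$, the Gibbs weight of $v$ is at most $n^{C_2}e^{H_v-n}$. The mean number of ordered pairs of particles whose lineages split during $du$ is $2e^{2\mathsf t-u}du$. Thus
$$
\Q\Big[\sum_we^{U_w};\mathcal M\Big]\le n^{C_2}\,\E\sum_{v,w}e^{R(v,w)/2}=n^{C_2}(1+n)e^n .
$$
Markov's inequality now gives (iii) as before.
\end{proof}

\section{The soft wall: proof of Theorem \ref{thm:wall}}\label{sec:wall}

We first compute with a hard wall, that is, with Brownian motion conditioned to stay positive. We then compare the soft wall with hard walls at heights $-K$ and $2K$.

\subsection{The hard wall}
For $x>0$, let $P_x^+$ be the law proportional to $e^{-aY_T}1_{\{\min_{[0,T]}Y\ge0\}}\W_x(dY)$. For $y>0$, put
$$
h_t(y):=\frac{y}{\sqrt{2\pi t^3}}e^{-y^2/2t},\qquad g_u(y):=\W_y\big[e^{-aY_u};\min\nolimits_{[0,u]}Y\ge0\big].
$$
Both functions are set to zero for $y\le0$. Let $\varphi_t$ be the centered Gaussian density of variance $t$. Brownian motion killed at $0$ has kernel $\varphi_t(y-x)-\varphi_t(y+x)$. After division by $x$, this tends to $2h_t(y)$ as $x\downarrow0$, with Gaussian domination in $y$. It follows that
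$$
\lim_{x\downarrow0}g_u(x)/x=\int2h_u(y)e^{-ay}dy=\gamma(u).
$$
The Markov property and two Gaussian integrals give
\begin{equation}\label{eq:ids}
\int2h_tg_u=\gamma(t+u),\qquad\int2h_th_u=\frac1{\sqrt{2\pi(t+u)^3}},\qquad\int2h_u=\sqrt{\frac2{\pi u}} .
\end{equation}

\begin{lemma}\label{lem:mean}
For $0<t<T$, let $m_T(t):=\lim_{x\downarrow0}P^+_x[Y_t]$. Then $m_n=m$, and $|m_T(t)-m(t)|\le CK$ for $0<t<n-K$. Moreover, Theorem \ref{thm:wall}(a) holds.
\end{lemma}

\begin{proof}
We have $\gamma(T)m_T(t)=\int2yh_t(y)g_{T-t}(y)\,dy$. Both $h$ and $g$ solve the heat equation on $(0,\infty)$ and vanish at $0$. Two integrations by parts give
$$
\gamma(T)m_T'(t)=\int_0^\infty y\,(h_t''g_{T-t}-h_tg_{T-t}'')\,dy=\int_0^\infty2h_tg'_{T-t}\,dy .
$$
Decomposing at the minimum, whose value we write as $y-z$, Lemma \ref{lem:min} gives
$$
g_u(y)=\int_0^ye^{-a(y-z)}\int_0^uh_{u'}(z)\gamma(u-u')\,du'\,dz .
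$$
Hence $g_u'=-ag_u+\int_0^uh_{u'}\gamma(u-u')\,du'$. With \eqref{eq:ids}, this yields $m_T'(t)=-a+\int_t^T\rho_T$.

There is a second expression for $m_T$. In the limit $x\downarrow0$, $Y_T$ has the law of a variable $\zeta_T$ with density proportional to $ze^{-az-z^2/2T}$ on $(0,\infty)$. Given $Y_T=z$, the density of $Y_t$ is proportional to $ye^{-y^2/2\sigma_T^2}\sinh(yz/(T-t))$, where $\sigma_T^2=t(T-t)/T$. This is the density of the norm of a three-dimensional Gaussian vector. Thus
\begin{equation}\label{eq:bessel}
m_T(t)=E\big\|\sigma_T\mathcal N+\tfrac tT\zeta_T\mathbf e\big\|,
\end{equation}
where $\mathbf e$ is a unit vector and $\mathcal N$ is a standard Gaussian vector in $\R^3$, independent of $\zeta_T$. In particular $m_T(0+)=0$, so $m_n=m$. Part (a) follows from $E\|\mathcal N\|=\sqrt{8/\pi}$ and $E\zeta_T\le\min(2/a,\sqrt{\pi T/2})$.

Comparing densities shows that $\zeta_T$ is stochastically nondecreasing in $T$, while $\zeta_T/\sqrt T$ is stochastically nonincreasing. Under the monotone coupling, therefore, $E|\zeta_T-\zeta_n|\le CK/\sqrt n$. Also $|\sigma_T-\sigma_n|^2\le|\sigma_T^2-\sigma_n^2|\le CK$. By \eqref{eq:bessel}, $|m_T(t)-m(t)|\le CK$.
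\end{proof}

The next lemma gives the effect of lowering the hard wall by $y$ on an interval.

\begin{lemma}\label{lem:notch}
Let $I$ have endpoints $t$ and $t+L$, where $0<L\le2\min(t,T-t-L)$. For $y\in\R$, define
$$
\Xi^+(y):=\lim_{x\downarrow0}\frac{\W_x\big[e^{-aY_T};\ Y\ge0\text{ on }[0,T]\setminus I,\ Y\ge-y\text{ on }I\big]}{g_T(x)} .
$$
For $|y|\le\sqrt L$, we have $\Xi^+(y)=1+y\big(1+O(|y|/\sqrt L)\big)\int_I\rho_T$.
\end{lemma}

\begin{proof}
Put $t'=T-t-L$. Decompose according to the value $z$ and the time $t+u$ of the minimum on $I$. By Lemma \ref{lem:min},
\begin{equation}\label{eq:notch}
\Xi^+(y)-1=\frac1{\gamma(T)}\int_{-y}^0dz\int_0^LD_1(z,u)D_2(z,u)\,du,
\end{equation}
where
$$
D_1(z,u):=\int2h_t(y'+z)h_u(y')\,dy',\qquad D_2(z,u):=\int2h_{L-u}(y')g_{t'}(y'+z)\,dy'.
$$
By \eqref{eq:ids}, $D_1(0,u)D_2(0,u)=\gamma(T)\rho_T(t+u)$.

The function $h_t$ is Lipschitz on $\R$ with constant $Ct^{-3/2}$. The function $g_{t'}$ is Lipschitz with constant $C\gamma(t')$. Indeed, for $y'>0$,
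$$
|g_{t'}'(y')|=\Big|\int_0^\infty e^{-az}\big(\varphi_{t'}'(y'-z)-\varphi_{t'}'(y'+z)\big)dz\Big|
\le2\min\big(\|\varphi'_{t'}\|_1,\,a^{-2}\|\varphi''_{t'}\|_\infty\big).
$$
The right side is at most $C\gamma(t')$ because $\Lambda(\theta)\ge c\min(1,\theta^{-2})$.

Using \eqref{eq:ids}, \eqref{eq:reg} and $L\le2\min(t,t')$, we obtain
$$
\frac{D_1(z,u)}{D_1(0,u)}=1+O\Big(\frac{|z|}{\sqrt u}\Big),\qquad
\frac{D_2(z,u)}{D_2(0,u)}=1+O\Big(\frac{|z|}{\sqrt{L-u}}\Big).
$$
By \eqref{eq:reg}, $\rho_T$ varies by a bounded factor on $I$. The inner integral in \eqref{eq:notch} is therefore $\gamma(T)\big(1+O(|z|/\sqrt L+z^2/L)\big)\int_I\rho_T$, and the lemma follows.
\end{proof}

\subsection{The mean height: proof of (b)}
Let $0<x\le K$. By Lemma \ref{lem:compare},
\begin{equation}\label{eq:dom}
\pi_\nu(\,\cdot\mid\min Y\ge-K)\ \text{ dominates the law of $Y-K$ under }P_x^+ .
\end{equation}
Letting $x\downarrow0$ and using Lemma \ref{lem:mean} gives the lower bound.

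For the upper bound, we modify the law in the statement in three ways. We remove the factors $e^{-bY_{t_l}}$, move the starting point to $2K+x$, and condition on $\min Y\ge2K$. By Lemma \ref{lem:compare}, this can only increase the mean of $Y_t$. On the event $\{\min Y\ge2K\}$, we have $\int e^{-bY}d\nu\le e^{-bK}\le\delta$. The modified law thus has density at most $e^\delta$ with respect to the law of $Y+2K$ under $P_x^+$. Letting $x\downarrow0$, the mean is at most $e^\delta(2K+m_T(t))\le m(t)+CK$. \qed

\subsection{The mean potential: proof of (c)}
Cut $I$ into intervals with lengths in $[L_*/2,L_*]$. It is enough to treat one piece. We call it $I$ again and denote its length by $L$. It satisfies the hypothesis of Lemma \ref{lem:notch}. By \eqref{eq:reg}, $\rho_T=(1+O(K/L))\rho_n$ on $I$, so we may work with
$$
\varrho:=\int_I\rho_T .
$$
By \eqref{eq:rhobound}, $cn^{-3/2}\le\varrho\le CL^{-1/2}$. Set
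$$
\varepsilon:=K^{1/2}L^{1/4},\qquad\omega:=\frac K\varepsilon=\frac\varepsilon{\sqrt L}=K^{1/2}L^{-1/4}.
$$
Taking $C_1$ large makes $\omega$ as small as we wish. In particular $3K\le\varepsilon$, and Lemma \ref{lem:notch} gives
\begin{equation}\label{eq:lognotch}
\log\Xi^+(y)=y\varrho\,(1+O(\omega)),\qquad|y|\le2\varepsilon .
\end{equation}

Now lower the soft wall by $y$ on $I$, and consider the partition function
$$
\Xi(y):=\W_0\Big[\exp\Big(-aY_T-\int e^{-b(Y_t+y1_I(t))}\nu(dt)\Big)\Big].
$$
We have $(\log\Xi)'(0)=bM_\nu(I)$. Since $\nu$ has finite support, $\Xi(y)$ is a finite-dimensional Gaussian integral, and its integrand is jointly log-concave in $y$ and the integration variables. By Pr\'ekopa's theorem \cite{Pr}, marginals of log-concave functions are log-concave. Hence $\log\Xi$ is concave, and
\begin{equation}\label{eq:concave}
\frac1\varepsilon\log\frac{\Xi(\varepsilon)}{\Xi(0)}\le bM_\nu(I)\le\frac1\varepsilon\log\frac{\Xi(0)}{\Xi(-\varepsilon)} .
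\end{equation}

\medskip\noindent{\it The upper bound.}
If $Y\ge\varepsilon+2K$ on $I$, then $e^{b\varepsilon}\int_Ie^{-bY}d\nu\le\delta$. Therefore
\begin{align*}
\frac{\Xi(-\varepsilon)}{\Xi(0)}&=\pi_\nu\Big[\exp\Big(-(e^{b\varepsilon}-1)\int_Ie^{-bY}d\nu\Big)\Big]\\
&\ge e^{-\delta}\pi_\nu(Y\ge\varepsilon+2K\text{ on }I)\ \ge\ e^{-\delta}(1-\delta)\,\Xi^+(-\varepsilon-3K).
\end{align*}
The last step uses $\pi_\nu(\min Y\ge-K)\ge1-\delta$, and then \eqref{eq:dom} with $x\downarrow0$. By \eqref{eq:lognotch} and \eqref{eq:concave},
$$
bM_\nu(I)\le\frac{\varepsilon+3K}{\varepsilon}\,\varrho\,(1+O(\omega))+C\delta=\varrho\,(1+O(\omega)).
$$

\medskip\noindent{\it The lower bound.}
Let $\nu':=e^{-b\varepsilon1_I}\nu$. The integrand of $\Xi(\varepsilon)$ is at least that of $\Xi(0)$. Restricting both to $\{Y\ge-K\text{ on }I\}$ gives
$$
(1-\delta)\,\Xi(0)\le\Xi(\varepsilon)\,\pi_{\nu'}(Y\ge-K\text{ on }I).
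$$
By Lemma \ref{lem:compare}, the last probability can only increase if we start the path at $2K+x$ and condition it to stay above $2K-\varepsilon1_I$. Such paths satisfy $\int e^{-bY}d\nu'\le\delta$, so removing the potential costs a factor of at most $e^\delta$. Shifting down by $2K$ and letting $x\downarrow0$, we get
$$
\pi_{\nu'}(Y\ge-K\text{ on }I)\le e^\delta\,\frac{\Xi^+(3K)}{\Xi^+(\varepsilon)} .
$$
By \eqref{eq:lognotch} and \eqref{eq:concave},
$$
bM_\nu(I)\ge\frac1\varepsilon\log\frac{\Xi^+(\varepsilon)}{\Xi^+(3K)}-C\delta=\varrho\,(1+O(\omega)).
$$
This completes the proof of Theorem \ref{thm:wall}. \qed

\section{Appendix}

\begin{lemma}\label{lem:green}
Let $d(v)$ be the distance from $v$ to $V_N^c$. For all $v,w\in V_N$,
$$
-4\log\frac N{d(v)}-C\le R(v,w)-n+4\log(1\vee\|v-w\|)\le C .
$$
\end{lemma}

\begin{proof}
Let $S$ be the exit point from $V_N$ of a simple random walk started at $w$. By \cite[Proposition 4.6.2 and Theorem 4.4.4]{LL}, $G_N(v,w)=E[\mathfrak a(S-v)]-\mathfrak a(w-v)$, where $\mathfrak a(z)=\frac2\pi\log(1\vee\|z\|)+O(1)$. It remains to note that $d(v)\le\|S-v\|\le2N$.
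\end{proof}

The following are the only results on extreme values that we use. They are due, in this order, to Bramson \& Zeitouni \cite{BZ}, Ding \cite[Theorem 1.1]{Di} and Bramson \cite{Br}.

\begin{lemma}\label{lem:max}
For the GFF, $\E\max\phi=2\sqrt{2/\pi}\,(\log N-\frac38\log\log N)+O(1)$, and
$$
\p(\max\phi\le\E\max\phi-y)\le C\exp(-ce^{cy}),\qquad0\le y\le(\log N)^{2/3}.
$$
For BBM, the median of the maximum at time $u$ is $\sqrt2u-\frac3{2\sqrt2}\log u+O(1)$ as $u\to\infty$.
\end{lemma}

The next formula is \cite[Chapter 2, Proposition 8.15]{KS}, after a reflection.

\begin{lemma}\label{lem:min}
For Brownian motion on $[0,L]$ started at $y$, the minimum $z$, the time $u$ of the minimum and the endpoint $y'$ have joint density $2h_u(y-z)h_{L-u}(y'-z)$.
\end{lemma}

The last lemma is the usual monotonicity of Brownian motion in a potential.

\begin{lemma}\label{lem:compare}
Fix finitely many times $t_j\in[0,T]$. For $i=1,2$, let $\mu_i$ be a probability measure proportional to
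$$
\prod_j\psi_{i,j}(Y_{t_j})\,1_{\{Y\ge\ell_i\text{ on }[0,T]\}}\,\W_{x_i}(dY).
$$
Here the $\psi_{i,j}$ are positive and continuous, with a $\W_{x_i}$-integrable product, and $\ell_i:[0,T]\to[-\infty,\infty)$ is a step function. Suppose that $x_1\le x_2$, that $\ell_1\le\ell_2$, and that each ratio $\psi_{2,j}/\psi_{1,j}$ is nondecreasing. Then $\mu_2$ stochastically dominates $\mu_1$.
\end{lemma}

\begin{proof}
First impose the constraints only on a finite grid that contains the $t_j$ and the jumps of the $\ell_i$. Let $f_i$ be the resulting densities of the values of $Y$ at the positive times of the grid. Then
$$
f_1(\mathbf y\wedge\mathbf y')f_2(\mathbf y\vee\mathbf y')\ge f_1(\mathbf y)f_2(\mathbf y').
$$
Indeed, this holds factor by factor. For the one-site weights it is the hypothesis. For the Gaussian kernels, including the first one, it follows from $\partial_y\partial_z\log\varphi_u(y-z)>0$. By the Holley-Preston inequality \cite{Pre}, the displayed condition implies that $f_2$ stochastically dominates $f_1$.

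Brownian bridges are monotone in their endpoints, so the domination extends to the laws of the paths. Along nested grids with dense union, these laws converge to $\mu_1$ and $\mu_2$ in total variation, by dominated convergence.
\end{proof}

\end{document}
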